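\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsthm,amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\scc}{\mathscr{C}}
\newcommand{\tcc}{\widetilde{\mathscr{C}}}
\newcommand{\scv}{\mathscr{V}}
\newcommand{\scm}{\mathscr{M}}
\newcommand{\scx}{\mathscr{X}}
\newcommand{\sco}{\mathscr{O}}
\newcommand{\srr}{\mathscr{R}}
\newcommand{\scd}{\mathscr{D}_{\mathrm{crys}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\HIw}{H^{1}_{\mathrm{Iw}}}
\newcommand{\Drig}{\mathbf{D}^{\dagger}_{\mathrm{rig}}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\Lan}{L_{p,\mathrm{an}}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

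\begin{document}

\title{Iwasawa theory of overconvergent modular forms:\\
comparing \emph{p}-adic \emph{L}-functions on the whole eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $p$-adic $L$-functions defined by overconvergent modular symbols and by Kato's Euler system are equal on the whole normalized cuspidal eigencurve, with no auxiliary Euler factor and no undetermined unit. They are therefore equal at every point, classical or not. Away from the Eisenstein components the equality holds on entire generalized eigenspaces. We also settle Hansen's conjecture on the zeta morphism of the eigencurve: it is false as stated, and true once isolated singularities are allowed.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Zeta elements over the eigencurve}

The $p$-adic $L$-function of a modular form can be built from Betti cohomology, by integrating between cusps, or from \'etale cohomology, by applying Perrin-Riou's regulator to Kato's zeta element \cite{Kato}. The first construction can be computed, and the second bounds Selmer groups. For classical forms of small slope they agree, since both are determined by critical $L$-values. Hansen \cite{Han} put Kato's classes in families, and extended the agreement to classical forms of critical slope which are locally indecomposable at $p$. A general overconvergent eigenform has no critical values, and need not be a limit of classical points. Analytic continuation then compares the two constructions only up to a period, which might be zero or infinite. In this article we show that they agree exactly, everywhere.

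Let $p$ be any prime and $N\geq1$ an integer prime to $p$, and identify $\overline{\Q}_p$ with $\mathbf{C}$. Let $\scc(N)$ be the reduced eigencurve of tame level $N$ for the operators $T_\ell$ ($\ell\nmid Np$), $U_p$ and $\langle d\rangle$. We write $\alpha$ for the $U_p$-eigenvalue and $\kappa$ for the weight, with weight $k$ meaning $y\mapsto y^{k-2}$. Each irreducible component is either cuspidal or a family of ordinary Eisenstein series. Following \cite{Han}, a point is \emph{crystalline of conductor $M$} if it comes from a $p$-stabilization $\mathbf{f}$ of a cuspidal newform $f$ of level $M\mid N$ and weight at least two. It is \emph{noble} if moreover $M=N$ and $\mathbf{f}$ spans its generalized eigenspace of overconvergent forms. Let $\scc$ be the normalization of the Zariski closure of the crystalline points of conductor $N$. Every overconvergent cuspidal eigensystem of finite slope occurs on $\scc$ for some $N$.

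Put $\Delta=\Gamma_1(N)\cap\Gamma_0(p)$, and let $\cD_\kappa$ be the module of distributions of weight $\kappa$. The cohomology $H^1(\Delta,\cD_\kappa)(1)$ gives two rank two bundles with Galois action on $\scc$, which agree generically (\S2.1). One is the Hecke quotient $\scv$ used by Hansen. The other is the sheaf $\scm$ of eigenclasses, whose fiber $\scm_x$ is a subspace of $H^1(\Delta,\cD_{\kappa_x})(1)$ for every $x$.

Let $\Gamma=\mathrm{Gal}(\Q(\mu_{p^\infty})/\Q)=\Z_p^\times$, with character space $\scx$. Let $V$ be $\scv(U)$ or $\scm(U)$ for a connected affinoid $U\subset\scc$, and let $\HIw(V)$ be its global Iwasawa cohomology. There are finitely many points $(x,\chi)\in U\times\scx$ for which $\chi$ is a subrepresentation of $V_x$. In \S3.1 we define an ideal $J$ with exactly these zeros, and the module $\bH(V)$ of meromorphic classes $Z$ with $JZ\subset\HIw(V)$. Thus $\bH(V)=\HIw(V)$ if every $V_x$ is irreducible.

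\begin{thm}\label{zeta}
Let $\mathscr{F}$ be $\scv$ or $\scm$. There is a unique system of $\sco(U)$-linear maps
\[
\bz:\mathscr{F}(U)\to\bH(\mathscr{F}(U)),
\]
compatible with restriction, whose fiber at each noble point is Kato's zeta morphism. The fiber is also Kato's morphism at each crystalline point of conductor $N$ where $\scc(N)$ is smooth. For $\mathscr{F}=\scm$, the fiber $\bz_x$ is injective at every point $x\in\scc$.
\end{thm}

Hansen's classes \cite[Theorems 1.1.3--1.1.5]{Han} depend on an auxiliary character, carry extra Euler factors, and are shown to be nonzero at noble points. Zeta morphisms for Hida families are due to Ochiai \cite{Och} and Fukaya--Kato \cite{FK}. Over deformation spaces they are due to Nakamura \cite{Nak} and Colmez--Wang \cite{CW}, for absolutely irreducible residual representations satisfying conditions at $p$. We make no assumption on the residual representation.

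\subsection{Analytic and algebraic \emph{p}-adic \emph{L}-functions}

A section $\Phi\in\scm(U)$ has an analytic $p$-adic $L$-function $\Lan(\Phi)\in\sco(U\times\scx)$. It is defined in \S2.2, and is the function of Stevens and Bella\"iche \cite{PS,Bel} whenever $\Phi$ comes from a modular eigensymbol. On the \'etale side we have the line bundle $\scd=\Drig(\scm^*)^{\Gamma=1,\varphi=\alpha}$ of \cite{KPX}, and each of its sections $\eta$ defines a regulator $\Log_\eta$. Let $\omega_{\mathbf f}$ denote the de Rham class of a classical form $\mathbf f$. Our main result is the following.

\begin{thm}\label{main}
\emph{i.} There is a unique global section $\eta$ of $\scd$ with $\langle\eta_x,\omega_{\mathbf f}\rangle=1$ at every noble point. It vanishes nowhere on $\scc$.

\emph{ii.} For every connected affinoid $U\subset\scc$ and every $\Phi\in\scm(U)$,
\[
\Lan(\Phi)=\Log_\eta(\bz(\Phi))\quad\text{in }\sco(U\times\scx).
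\]

\emph{iii.} For every point $x\in\scc$ and every nonzero $\Phi\in\scm_x$, we have $\Lan(\Phi)=\Log_{\eta_x}(\bz_x(\Phi))\neq0$.
\end{thm}

The normalization of $\eta$ is Kato's, so at noble points of critical slope part iii is \cite[Theorem 1.2.1]{Han}. For odd $p$, the eigencurve is also smooth at the locally split points of critical slope \cite{Bel,NT}. There part iii identifies Bella\"iche's $L$-function with the regulator of Kato's class, without the CM hypothesis of \cite{LLZ}. But the theorem applies equally in weight one, in non-integral weight, at Eisenstein points, and on each branch through a singular point.

Two-variable comparisons were known in small neighborhoods of classical points. Wang \cite{Wang} treats noncritical points, up to constants. Benois and B\"uy\"ukboduk treat the same points up to a unit and Euler factors at $N$ \cite[Theorem A]{BB1}, and then $\theta$-critical points of ramification index two \cite{BB2}. The closest global result is that of Colmez and Wang \cite{CW}. Under the residual hypotheses above, they use the $p$-adic Langlands correspondence to identify Kato's class in families with the symbol $(0,\infty)$ on completed cohomology.

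The equality does not in fact require us to normalize the curve, to pass to newforms, or to take eigenclasses.

\begin{thm}\label{all}
Let $x\in\scc(N)$ lie on no Eisenstein component; for instance, let $x$ be any point of positive slope. Let $H_x$ be its generalized eigenspace in $H^1(\Delta,\cD_{\kappa_x})(1)$. There are a canonical map $\bz_x:H_x\to\HIw(H_x)\otimes\mathrm{Frac}\,\Z_p[[\Gamma]]$ and a canonical element $\eta_x\in\Drig(H_x^*)^{\Gamma}$ such that
\[
\Lan(\Phi)=\Log_{\eta_x}(\bz_x(\Phi))\quad\text{for all }\Phi\in H_x .
\]
\end{thm}

Neither object on the right is defined through $\Lan$. The map $\bz_x$ is characterized by the Beilinson--Kato classes, as in (\ref{eq:z}), and $\eta_x$ by restriction to the Tate curve, as in (\ref{eq:eta}).

Here is the strategy. Density of classical points gives the identity of Theorem \ref{main}.ii with $\bz$ and $\eta$ meromorphic on $\scc$. The map $\bz$ has no pole along any $\{x\}\times\scx$, because the paths which index Kato's classes generate the cohomology in every weight. The section $\eta$ has no pole, because its image in $B_{\mathrm{dR}}^+$ can be constructed directly in every weight. Finally $\Lan$ is injective on every fiber, by a connectivity argument for $\mathrm{SL}_2(\Z[1/p])$. The identity then leaves no room for a zero of $\bz$ or of $\eta$. We do not prove that $\Lan(\Phi)$ is nonzero on each connected component of $\scx$ allowed by its sign.

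\subsection{A conjecture of Hansen}

Conjecture 1.3.1 of \cite{Han} predicts a morphism of sheaves $\scv\to\mathscr{H}^1_{\mathrm{Iw}}(\Q,\scv)$ on $\scc$ which specializes to Kato's morphism at noble points. In other words, it predicts Theorem \ref{zeta} with $\HIw$ in place of $\bH$.

\begin{thm}\label{conj}
\emph{i.} The conjecture holds outside the discrete set of points $x\in\scc$ for which $\scv_x$ contains a character of $\Gamma$.

\emph{ii.} If $p$ is odd and $N\not\equiv2\bmod4$, the conjecture is false on $\scc$.
\end{thm}

The failure occurs at Eisenstein series of critical slope, where other degenerations of Euler systems have been studied in \cite{LR,PRW}. A holomorphic zeta element there would force the Eisenstein series to vanish at the cusp $0$.

\subsection*{Notation}

We write $E_x$ for the residue field at $x$, $\sigma_a\in\Gamma$ for the element attached to $a\in\Z_p^\times$, and $F_\infty$ for complex conjugation. We put $\Q_\infty=\Q(\mu_{p^\infty})$, and trivialize Tate twists by $\epsilon=(e^{2\pi i/p^n})_n$. The Robba ring over $A$ is $\srr_A$, with variable $T$, and $\srr_A^+$ is its subring of power series.

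Our modular curves classify embeddings of $\mu_N$, so that the cusp $\infty$ is rational. The Atkin--Lehner map at $N$ identifies the sheaf called $\scv$ in \cite{Han} with the pullback of our $\scv(1)$ by the involution $x\mapsto x^c$ of loc.\ cit. This does not affect the conjecture. Orientation conventions vary between our sources; the resulting signs are fixed in Lemmas \ref{ES} and \ref{classical}.

\subsection*{Acknowledgements}

Several ideas below are borrowed. Interpolating Kato's classes by a Dirac measure, and the regulator over the eigencurve, come from \cite{Han,Wang}. Defining a zeta morphism on modular symbols comes from \cite{FK,Nak}. Partial modular symbols come from \cite{DD,BD}. Section 2.3 adapts to distributions the idea behind the Kirillov model of \cite{CW}. Proposition \ref{inj} is related to work of Kim and Sun \cite{KS} on generating homology by symbols with $p$-power denominator.

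\section{Background on overconvergent cohomology}

\subsection{Distributions and the eigencurve}

Let $A$ be an affinoid algebra with a continuous character $\kappa:\Z_p^\times\to A^\times$. Let $\cD_A$ be the module of $A$-valued locally analytic distributions on $\Z_p$. The Amice transform $\mu\mapsto\int(1+T)^y\,d\mu$ identifies it with $\srr_A^+$. A matrix $g=\mat abcd\in M_2(\Z_p)$ with $p\mid c$, $p\nmid d$ and $\det g\neq0$ acts by
\[
\int F\,d(g\mu)=\int\kappa(cy+d)\,F\Big(\frac{ay+b}{cy+d}\Big)\,d\mu(y).
\]
The operator $U_p$ is defined by the matrices $\beta_b=\mat pb01$, $0\le b<p$.

Let $Y$ be the moduli stack over $\Q$ of elliptic curves $E$ with an embedding of $\mu_N$ and a subgroup $C$ of order $p$. Put
\[
T^\times=\{v\in T_pE: v\bmod p\notin C\}.
\]
For $E=\mathbf{C}/(\Z\tau+\Z)$ and $C=\langle1/p\rangle$, these are the unit multiples of the vectors $\tau-y$, $y\in\Z_p$. In this way $\cD_A$ is dual to the locally analytic functions on $T^\times$ which are homogeneous of degree $\kappa$. It is therefore a representation of $\pi_1(Y)$, and $G_\Q$ acts on $H^1(\Delta,\cD_A)=H^1(Y_{\overline\Q},\cD_A)$, commuting with the Hecke operators. In weight $k\ge2$, integrating $v^{k-2}$ gives a surjection $\cD_k\to\mathrm{Sym}^{k-2}V_pE$. It is surjective on $H^1$, as $\Delta$ is virtually free.

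We use the following standard facts; see \cite[\S\S2.2--2.3]{Han} and \cite{AIS,Book}. For a slope datum $(\Omega,h)$, with $\Omega=\mathrm{Sp}\,W$ a connected affinoid in weight space, the module
\[
H_{\Omega,h}=H^1(\Delta,\cD_W)^{\leq h}(1)
\]
is finite projective over $W$, and its formation commutes with base change. Its Galois action is continuous and unramified outside $Np$. The Hecke algebras of these modules are reduced, and their spectra glue to $\scc(N)$. The modules glue to a coherent sheaf $\scv(N)$.

Let $\tcc$ be the normalization of the union of all cuspidal components, so $\scc$ is open and closed in $\tcc$. Let $\scv$ be the pullback of $\scv(N)$ to $\tcc$, modulo torsion. For $U=\mathrm{Sp}\,A\subset\tcc$ lying over $(\Omega,h)$, let
\[
\scm(U)\subset H_{\Omega,h}\otimes_WA\subset H^1(\Delta,\cD_A)(1)
\]
be the submodule on which each of $T_\ell$, $U_p$, $\langle d\rangle$ acts by its image in $A$. These glue to a vector bundle $\scm$. The submodule is saturated, so $\scm_x$ embeds in $H^1(\Delta,\cD_{E_x})(1)$. The natural map $\scm\to\scv$ is generically an isomorphism, and both bundles have rank two on $\scc$. The operators $U_\ell$ for $\ell\mid N$ act on both.

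For a crystalline point $x$ of weight $k$, let $V_x^{\cl}$ be the largest quotient of $H^1(Y_{\overline\Q},\mathrm{Sym}^{k-2}V_pE)(1)\otimes E_x$ with the eigenvalues of $x$. Call $x$ \emph{good} if $k\geq4$, $2v_p(\alpha_x)<k-1$, and $\scc(N)$ is \'etale over weight space at $x$. At a good point $\scm_x=\scv_x=V_x^{\cl}$, by the control theorem.

Call a connected affinoid $U\subset\tcc$ \emph{large} if it contains infinitely many good points. These are then Zariski dense in $U$ and have unbounded weights. Every connected affinoid neighborhood of a point of integer weight is large, and every component of $\tcc$ has such a point. Since $\tcc$ is finite over the product of weight space with the affine line, it is an increasing union of affinoids. Hence every connected affinoid of $\tcc$ lies in a large one.

\subsection{Partial modular symbols}

Put $\mathbf P=\mathbf P^1(\Q)\smallsetminus\Z_p=\Gamma_0(p)\infty$. A \emph{partial symbol} is a $\Delta$-equivariant map $\Phi:\mathbf P\times\mathbf P\to\cD_A$ with $\Phi\{r,s\}+\Phi\{s,s'\}=\Phi\{r,s'\}$. Its class in $H^1(\Delta,\cD_A)$ is that of $\gamma\mapsto\Phi\{\infty,\gamma\infty\}$. The class map commutes with the diamond operators and with
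\[
(U_p\Phi)\{r,s\}=\sum_b\beta_b\Phi\{\beta_b^{-1}r,\beta_b^{-1}s\}.
\]

\begin{lem}\label{partial}
A partial symbol is determined by its class. Every local section of $\scm$ is the class of a partial symbol.
\end{lem}

\begin{proof}
For $r=g\infty$ with $g\in\Gamma_0(p)$, put $u_r=g\mat1N01g^{-1}\in\Delta$. The operator $u_r-1$ is conjugate to multiplication by $(1+T)^N-1$, which is $T$ times a unit. So it is injective with cokernel $A$. If $\Phi\{\infty,\gamma\infty\}=(\gamma-1)m$, then $r\mapsto\Phi\{\infty,r\}+m$ is equivariant. Its value at $r$ is fixed by $u_r$, hence zero, and so $\Phi=0$.

Restriction to $\langle u_r\rangle$ defines a map $\scm\to\sco_{\tcc}$. At a good point it is the residue at $r$ of a classical cuspidal class. So it vanishes identically. If $c$ is a cocycle representing a section of $\scm$, then $u_r$ therefore has a unique fixed point $m_r$ for the affine action $\gamma*m=\gamma m+c(\gamma)$. Uniqueness gives $m_{\gamma r}=\gamma*m_r$, and we take $\Phi\{r,s\}=m_s-m_r$.
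\end{proof}

For a partial symbol $\Phi$ of finite slope, define a distribution on $\Z_p^\times$ and its Mellin transform by
\[
\mu_\Phi=\sum_{b=1}^{p-1}\beta_b\,(U_p^{-1}\Phi)\{-b/p,\infty\},\qquad
\Lan(\Phi)(\chi)=\int\chi\,d\mu_\Phi .
\]
If $\Phi$ is the restriction of a modular symbol of finite slope, then $\mu_\Phi=\Phi\{0,\infty\}|_{\Z_p^\times}$, as in Stevens's definition.

\begin{prop}\label{inj}
Let $\Phi$ be a partial symbol over a finite extension of $\Q_p$, of any weight. Suppose that $\Phi$ is an eigenvector for the diamond operators, and that $U_p\Phi=\alpha\Phi$ with $\alpha\neq0$. If $\Lan(\Phi)=0$, then $\Phi=0$.
\end{prop}

\begin{proof}
For $\beta=\mat{p^n}b01$ with $n\geq0$ and $b\in\Z$, the equation $U_p^n\Phi=\alpha^n\Phi$ gives
\begin{equation}\label{eq:ball}
\Phi\{r,s\}|_{b+p^n\Z_p}=\alpha^{-n}\beta\,\Phi\{\beta^{-1}r,\beta^{-1}s\}.
\end{equation}
As $\beta$ acts injectively, $\mu_\Phi=0$ means that $\Phi\{-b/p^n,\infty\}=0$ whenever $n\geq1$ and $p\nmid b$.

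Let $G$ be the group of matrices over $\Z[1/p]$ with determinant in $p^{\Z}$ and lower left entry divisible by $N$. Consider the graph whose edges are the pairs $\{g0,g\infty\}$ with $g\in G$.

\emph{Step 1: $\Phi$ vanishes on each edge with both ends in $\mathbf P$.} For such an edge, the ball $g^{-1}\Z_p\subset\mathbf P^1(\Q_p)$ contains neither $0$ nor $\infty$. So it equals $h\Z_p$, where $h=\mat{p^i}001\mat{p^n}b01$ with $n\ge1$ and $p\nmid b$. The element $gh\in G$ stabilizes $\Z_p$, so it is a power of $p$ times some $\gamma\in\Gamma_0(Np)$. The edge is $\gamma\{-b/p^n,\infty\}$, and $\Phi$ is equivariant for $\gamma$ up to a scalar.

\emph{Step 2: $\infty$ is joined to $\gamma\infty$ for each $\gamma\in\Delta$.} By Vaserstein's theorem \cite{Vas,Lie}, the matrices $\mat1b01$ and $\mat10{Nb}1$ with $b\in\Z[1/p]$ generate the group of all elements of $\mathrm{SL}_2(\Z[1/p])$ congruent to $\mat1*01$ modulo $N$. Each generator fixes an end of the edge $\{0,\infty\}$, so it preserves the connected component of that edge.

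\emph{Step 3: two neighbors of a vertex can be joined by a path avoiding that vertex.} The matrix $\mat0{-1}N0$ normalizes $G$ and exchanges $0$ and $\infty$, so we may take the vertex to be $\infty$. Its neighbors are the elements of $\Z[1/p]$. Choose $e\geq1$ with $N\mid m:=1-p^e$. The elements $\mat10m1$ and $\mat11m1$ of $G$ show that $1/m$ is adjacent to $0$ and to $1$. Applying $y\mapsto p^ny+b$ joins $b$ to $b+p^n$ without passing through $\infty$, for all $b\in\Z[1/p]$ and $n\in\Z$. This proves the claim.

Now fix $\gamma\in\Delta$ and $y\in\Z_p$. By Steps 2 and 3, some path from $\infty$ to $\gamma\infty$ avoids $y$. Choose a ball $\beta\Z_p=b+p^n\Z_p$ containing $y$ and no vertex of the path. The image of the path under $\beta^{-1}$ has all its vertices in $\mathbf P$. By Step 1 and (\ref{eq:ball}), $\Phi\{\infty,\gamma\infty\}$ vanishes on this ball. Since $y$ was arbitrary, the class of $\Phi$ is zero.
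\end{proof}

\subsection{The period at the Tate curve}

Put $B_j=B_{\mathrm{dR}}^+/t^j$. For every $(A,\kappa)$ we construct $A$-linear, $G_{\Q_p}$-equivariant maps
\[
\rho_j:H^1(\Delta,\cD_A)(1)\to A\,\widehat\otimes\,B_j ,
\]
compatible with change of $j$ and of $A$. We write $\rho$ for their inverse limit.

The Tate curve $\mathbf G_m/q^{\Z}$ over $R=\Q_p\langle(q/p)^{\pm1}\rangle$, with its subgroups $\mu_N$ and $\mu_p$, gives a map $\Pi:=\pi_1(\mathrm{Spec}\,R)\to\pi_1(Y)$. Let $\Pi'$ be the kernel of $\Pi\to G_{\Q_p}$, and let $\Pi''\subset\Pi'$ be the subgroup fixing the $p$-power roots of $q$. Then $\Pi'/\Pi''=\Z_p(1)$. Let $\mathbb B_j$ and $\mathbb B_j^\infty$ be the rings $\mathbb B^+_{\mathrm{dR}}/t^j$ attached to the completed universal cover of $R$ and to $\mathbf C_p\langle(q/p)^{\pm1/p^\infty}\rangle$. By almost purity (see \cite[\S6]{Sch}),
\[
H^0(\Pi'',\mathbb B_j)=\mathbb B_j^\infty,\qquad H^1(\Pi'',\mathbb B_j)=0 .
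\]
An element of $\mathbb B_j^\infty$ is uniquely a convergent sum $\sum_{i\in\Z[1/p]}b_i[q^\flat/p^\flat]^i$ with $b_i\in B_j$. Taking $b_0$ defines a continuous $\Pi$-equivariant map $\mathrm{CT}:\mathbb B_j^\infty\to B_j$.

On the Tate curve we have $T^\times=\Z_p^\times\times T^1$, where $T^1$ is the $\Z_p(1)$-torsor of compatible systems of $p$-power roots of $q$. So, as a $\Pi$-module, $\cD_A$ consists of the distributions on $T^1$, whatever the weight. Let $L_j$ be the dual of the space of polynomial functions of degree less than $j$ on $T^1$. There is an equivariant map $\cD_A\to L_j\otimes A$. Each $v\in T^1$ has an invertible Teichm\"uller lift $[v]\in\mathbb B_j^\infty$. Since $[\epsilon^yv]=e^{ty}[v]$, the function $v\mapsto[v]^{-1}$ is polynomial of degree less than $j$. We obtain a $\Pi$-equivariant map
\[
\mathbb B_j^\infty\otimes L_j\to B_j,\qquad b\otimes\mu\mapsto\int_{T^1}\mathrm{CT}\big(b\,[v]^{-1}\big)\,d\mu(v),
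\]
and hence a map
\[
H^1(\Pi',L_j)\to H^1(\Pi',\mathbb B_j\otimes L_j)=H^1(\Z_p(1),\mathbb B_j^\infty\otimes L_j)\to H^1(\Z_p(1),B_j)=B_j(-1).
\]
By the open mapping theorem it is continuous on the Banach space of cocycles. It therefore extends to cocycles with values in $L_j\otimes A$, and this defines $\rho_j$.

For a cusp form $g$ of weight $k$ on $Y$, put $\omega_g=g(q)\frac{dq}q(\frac{du}u)^{k-2}$, where $u$ is the coordinate on $\mathbf G_m$. We view it in $\mathrm{Fil}^0\mathbf D_{\mathrm{dR}}$ of $H^1(Y_{\overline\Q},\mathrm{Sym}^{k-2}V_pE)(1)$.

\begin{lem}\label{ES}
In weight $k\geq2$, the map $\rho_1$ factors through $H^1(Y_{\overline\Q},\mathrm{Sym}^{k-2}V_pE)(1)$. Its $\mathbf C_p$-linear extension sends $\omega_g\bmod t$ to $a_1(g)$, up to a sign depending only on the parity of $k$.
\end{lem}

\begin{proof}
Let $\mathrm{HT}:T_pE\to\omega\otimes\widehat{\mathcal O}$ be the Hodge--Tate map. Faltings's Eichler--Shimura map is $\mathrm{Sym}^{k-2}\mathrm{HT}$ followed by the edge map $H^1(\omega^{k-2}\otimes\widehat{\mathcal O}(1))\to H^0(\omega^{k-2}\otimes\Omega^1)$; see \cite{Fal,RC}. It sends $\omega_g\bmod t$ to $\pm\omega_g$. Indeed, the graded de Rham complex of $\mathrm{Sym}^{k-2}$ projects onto that of its top Hodge piece $\omega^{k-2}$, and on horizontal sections this projection is $\mathrm{Sym}^{k-2}\mathrm{HT}$.

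On the Tate curve, $\mathrm{HT}(v)=\pm du/u$ for all $v\in T^1$. So the first map sends a distribution to its total mass, which is its image in $L_1$. The edge map identifies $H^1(\Z_p(1),R_{\mathbf C_p})(1)$ with $R_{\mathbf C_p}\,dq/q$. Finally $[v]=q$ in $\mathbb B_1^\infty$, so $\rho_1$ takes the coefficient of $q$.
\end{proof}

The parity $\kappa(-1)$ is locally constant, and we absorb this sign into $\rho$.

\section{Big zeta elements}

\subsection{Iwasawa cohomology in families}

Let $\mathrm{Sp}\,A$ be a smooth connected affinoid curve, and put $\Lambda_A=A^\circ[[\Gamma]][1/p]$. This is a finite product of rings $A^\circ[[X]][1/p]$. Let $\cS$ be the set of elements which, in each factor, are a unit times a monic polynomial in $X$ with topologically nilpotent lower coefficients. For $\lambda\in\cS$, the module $\Lambda_A/\lambda$ is finite free over $A$, and every fiber $\lambda_x$ is a non-zero-divisor. The set $\cS$ contains the non-zero-divisors of $\Z_p[[\Gamma]]$.

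Let $V$ be a finite projective $A$-module with a continuous action of $G_{\Q,Np\infty}$, such that some fiber has no $G_{\Q_\infty}$-invariants. This holds for all the families below, since the fibers at good points are sums of absolutely irreducible representations of dimension two. Put
\[
\HIw(V)=H^1(G_{\Q,Np\infty},V\otimes_A\Lambda_A),
\]
where $g$ acts on $\Lambda_A$ by the inverse of its image in $\Gamma$. An element of $\cS^{-1}\HIw(V)$ has a fiber in $\HIw(V_x)\otimes\mathrm{Frac}\,\Z_p[[\Gamma]]$ at \emph{every} point $x$.

The module of coinvariants $Q_0=(V^*)_{G_{\Q_\infty}}$ is $A$-torsion, hence finite-dimensional over $\Q_p$. Make it a $\Lambda_A$-module through the inverse of the action of $\Gamma$, and let $J$ be its annihilator. For every finite $\Lambda_A$-module $P$ we have
\begin{equation}\label{eq:H0}
H^0(G_\Q,V\otimes_AP)=\mathrm{Hom}_{\Lambda_A}(Q_0,P).
\end{equation}
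We define $\bH(V)=\{Z\in\cS^{-1}\HIw(V):JZ\subset\HIw(V)\}$.

\begin{lem}\label{iw}
\emph{i.} $\HIw(V)$ has no $\cS$-torsion and no $A$-torsion.

\emph{ii.} If $Z\in\cS^{-1}\HIw(V)$ has infinitely many zero fibers, then $Z=0$.

\emph{iii.} For $Z\in\cS^{-1}\HIw(V)$ the following are equivalent: \emph{(a)} $Z\in\bH(V)$; \emph{(b)} $Z_x\in\HIw(V_x)$ for infinitely many $x$; \emph{(c)} $aZ\in\HIw(V)$ for some nonzero $a\in A$.
\end{lem}

\begin{proof}
If $b$ lies in $\cS$ or in $A\smallsetminus0$, then $\Lambda_A/b$ has no nonzero finite-dimensional submodule. Part i follows from (\ref{eq:H0}) and the long exact sequence. In the same way $\HIw(V_x)$ is torsion-free outside the support of $Q_0$.

Choose $g_1,\dots,g_m\in G_{\Q_\infty}$ such that $d:V\to V^m$, $v\mapsto(g_iv-v)_i$, is injective. Choose an $A$-linear map $s:V^m\to V$ with $sd=a\in A\smallsetminus0$. Write $Z=\lambda^{-1}[c]$ for a cocycle $c$, and put
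\[
c'=ac-\partial\big(s(c(g_1),\dots,c(g_m))\big).
\]
If $c_x$ is a coboundary, then $c'_x=0$. If this happens for infinitely many $x$, then $c'=0$, which proves ii. The same argument modulo $\lambda$ shows that (b) forces $c'\equiv0\bmod\lambda$, which gives (c).

Under (c), the image of $[c]$ in $H^1(V\otimes\Lambda_A/\lambda)$ is killed by $a$. So it comes from $H^0(V\otimes\Lambda_A/(\lambda,a))$, and it is killed by $J$. This gives (a). Finally $J\cap A\neq0$, so (a) implies (b).
\end{proof}

\subsection{Kato's classes}

Let $x$ be a crystalline point with newform $f$ of weight $k$. Then $V_x^{\cl}$ is a sum of copies of the representation which Kato denotes $V(f^*)(k-1)$, through maps induced by algebraic correspondences. His zeta morphism \cite[Theorem 12.5]{Kato}, applied to each copy, gives
\[
\bz_f:V_x^{\cl}\to\HIw(V_x^{\cl}),\qquad \bz_f\circ F_\infty=-\sigma_{-1}\bz_f .
\]
Put $P_\ell(X)=1-T_\ell X+\ell\kappa(\ell)\langle\ell\rangle X^2$ for $\ell\nmid Np$, and $P_\ell(X)=1-U_\ell X$ for $\ell\mid N$. Let $P_{\ell,f}$ be the Euler polynomial of $f$. By the theory of oldforms, $P_{\ell,f}/P_\ell$ is a polynomial with coefficients in $\mathrm{End}(V_x^{\cl})$. We set
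\[
\bz_x^{\cl}=\prod_{\ell\mid N}(P_{\ell,f}/P_\ell)(\ell^{-1}\sigma_\ell^{-1})\cdot\bz_f .
\]
This is just $\bz_f$ when $f$ has level $N$.

A point of $\varprojlim_rY_1(Np^r)$ is a triple $(E,P,v)$, with $P$ of order $N$ and $v\in T_pE$ primitive. Divide $E$ by $P$ and by $v\bmod p$. Equip the quotient with $E[N]/\langle P\rangle=\mu_N$, the image of $E[p]$, and the vector $v/p$. This identifies the tower with the cover $T^\times$ of $Y$. Hence
\[
\mathbb H:=\varprojlim_rH^1(Y_1(Np^r)_{\overline\Q},\Z_p(1))=H^1(Y_{\overline\Q},\Z_p[[T^\times]])(1).
\]
Measures define distributions, so there are continuous Galois-equivariant maps from the compact group $\mathbb H$ to each $H_{\Omega,h}$ and to each $\scv(U)$. We use the same letter for a class and for its images.

Let $\xi=(a,B)$ be a pair of integers with $B>0$ and $Np\mid B$. By Poincar\'e duality, the path from $a/B$ to $\infty$ defines an element $\delta_\xi\in\mathbb H$. Choose $c>1$ with $c\equiv1\bmod6pB$. The classes
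\[
{}_{c,c}z^{(p)}_{1,Np^r,p^n}(2,1,1,a(B),\mathrm{prime}(B))\qquad(r\geq2,\ n\geq1)
\]
of \cite[\S8.9]{Kato} are compatible under the trace maps in $r$ and $n$. They define $Z_\xi\in\HIw(\mathbb H)$. Put
\[
\lambda_\xi=(c^2-c\,\sigma_c)\,(c^2-c\,\kappa(c)^{-1}\sigma_c)\prod_{\ell\mid B,\ \ell\neq p}P_\ell(\ell^{-1}\sigma_\ell^{-1}).
\]

\begin{prop}[Kato]\label{kato}
At each crystalline point, $Z_\xi=\lambda_\xi\,\bz_x^{\cl}(\delta_\xi)$ in $\HIw(V_x^{\cl})$.
\end{prop}

\begin{proof}
The map $\mathbb H\to V_x^{\cl}$ is the moment map $[v]\mapsto v^{k-2}$ to level $Y_1(Np^2)$, followed by a combination of correspondences. For $r'=1$, Kato's class of weight $k$ is by definition the trace of the weight two class multiplied by $v^{k-2}$ \cite[\S8.4]{Kato}; compare \cite[Theorem 3.1.1]{Han}, where $r'=k-1$. So the moments of $Z_\xi$ and $\delta_\xi$ are
\[
\big({}_{c,c}z^{(p)}_{1,Np^2,p^n}(k,1,1,a(B),\mathrm{prime}(B))\big)_n\quad\text{and}\quad\delta_{1,Np^2}(k,1,a(B)).
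\]
At the level of the newform, the asserted formula is \cite[Lemma 13.10]{Kato}. Its proof applies at level $Np^2$, as follows. Theorems 5.6 and 9.6 of \cite{Kato} hold at that level, and involve only Hecke operators prime to $B$. They show that the two sides have the same dual exponentials in the twist belonging to $s=k-1$, at all layers $\Q(\mu_{p^n})$. These dual exponentials determine a global Iwasawa class, by Theorems 12.4 and 12.5 of \cite{Kato} and the nonvanishing of $L(f,\chi,k-1)$ for almost all $\chi$ of $p$-power conductor.
\end{proof}

\begin{lem}\label{gen}
Let $V$ be $\scv(U)$ for a connected affinoid $U=\mathrm{Sp}\,A$, or a Hecke summand of $H_{\Omega,h}$ with $A=W$. Then the $\delta_\xi$ generate $V$ over $A$, and each $\lambda_\xi$ is invertible on $\cS^{-1}\HIw(V)$.
\end{lem}

\begin{proof}
The paths from $a/B$ to $\infty$ generate the homology of each $X_1(Np^r)$ relative to its cusps. So the $\delta_\xi$ span a dense subgroup of $\mathbb H$. The image of $\Z_p[[T^\times]]\otimes W$ is dense in $\cD_W$, since it contains the Dirac masses. The same then holds for cocycles on a free subgroup of finite index in $\Delta$. Corestriction followed by the slope projector maps the $\cD_W$-valued cocycles continuously onto $H_{\Omega,h}$. Submodules of $H_{\Omega,h}$ are closed, so the $\delta_\xi$ generate it. The first claim follows.

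For the second, it suffices by Cayley--Hamilton to show that $\det(\lambda_\xi\mid V\otimes\Lambda_A)\in\cS$. Up to a unit this is a product of terms $P(\sigma)$, with $\sigma\in\Gamma$ of infinite order, $P\in A[X]$ and $P(0)=1$. Let $\theta$ be one of the operators $T_\ell,U_\ell,\langle\ell\rangle,\kappa(\ell),\kappa(c)$. It preserves the image of $\mathbb H$, which is compact and spans $V$. So its powers are relatively compact, and $\theta^m-\theta^n$ is topologically nilpotent for some $m>n$. Hence its eigenvalues at all points are integral and reduce into one finite field.

It follows that the coefficients of $P$ lie in $A^\circ$, and that their images in $A^\circ/A^{\circ\circ}$ are algebraic over $\mathbf F_p$. This ring is reduced and connected, so the images lie in a finite subfield $\mathbf F$. In each factor of $\Lambda_A$, the element $\sigma$ reduces to a nonconstant power series. So $P(\sigma)$ reduces to a nonzero element of $\mathbf F[[X]]$, and Weierstrass preparation applies.
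\end{proof}

\subsection{The zeta morphism}

\begin{prop}\label{zV}
Let $U=\mathrm{Sp}\,A\subset\tcc$ be large and $V=\scv(U)$. There is a unique $A$-linear map $\bz:V\to\bH(V)$ with fiber $\bz_x^{\cl}$ at each good point. It satisfies $\bz\circ F_\infty=-\sigma_{-1}\bz$ and
\begin{equation}\label{eq:z}
\lambda_\xi\,\bz(\delta_\xi)=Z_\xi\quad\text{for all }\xi .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{gen} we may write $v\in V$ as $\sum a_\xi\delta_\xi$, and put $\bz(v)=\sum a_\xi\lambda_\xi^{-1}Z_\xi$. By Proposition \ref{kato}, its fiber at a good point is $\bz_x^{\cl}(v_x)\in\HIw(V_x)$. Lemma \ref{iw}.iii gives $\bz(v)\in\bH(V)$. Independence of the $a_\xi$, and all the other assertions, follow from Lemma \ref{iw}.ii.
\end{proof}

Put $K=\mathrm{Frac}\,A$. By Lemma \ref{iw}.iii, $\bz$ extends to a map $V\otimes K\to\HIw(V)\otimes K$.

\begin{lem}\label{lattice}
If $U\subset\scc$, then $\bz(V_1)\subset\bH(V_1)$ for every Galois-stable $A$-lattice $V_1\subset V\otimes K$.
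\end{lem}

\begin{proof}
We must show that $\bz(V_1)\subset\cS^{-1}\HIw(V_1)$. Scale $V_1$ into $V$ and take a composition series of $V/V_1$. We may then assume that the claim holds for a lattice $V_2\supset V_1$ with $Q=V_2/V_1$ simple. Let $\mathfrak m\subset A$ be the maximal ideal killing $Q$. By linearity, $\bz(\mathfrak mV_2)\subset\cS^{-1}\HIw(V_1)$. This settles the case $\dim Q=2$.

Otherwise $Q$ is a character, on which $F_\infty$ acts by a sign $e$. Both eigenspaces of $F_\infty$ in $V_2$ have rank one, so $V_1=\mathfrak mV_2^{e}\oplus V_2^{-e}$. For $v\in V_2^{-e}$ we have $\sigma_{-1}\bz(v)=e\,\bz(v)$. Now $Q$ is a Dirichlet character times a character of $\Gamma$. The weak Leopoldt conjecture for cyclotomic extensions, a theorem of Iwasawa, and the Euler characteristic formula show that $\HIw(Q)^{\sigma_{-1}=e}$ is torsion over $\Z_p[[\Gamma]]$. So $\bz(v)$ maps to zero in $\cS^{-1}\HIw(Q)$, and it lies in $\cS^{-1}\HIw(V_1)$.
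\end{proof}

\begin{proof}[Proof of Theorem \ref{zeta}, except for injectivity, and of Theorem \ref{conj}.i]
Proposition \ref{zV} and Lemma \ref{lattice} define $\bz$ on large affinoids, compatibly, and hence on all connected affinoids by restriction. Suppose $\scc(N)$ is smooth at a crystalline point $x$ of conductor $N$, as it is at noble points. The torsion-free sheaf $\scv(N)$ is then free of rank two near $x$. Its fiber surjects onto $V_x^{\cl}$, so the two are equal. Proposition \ref{kato} and (\ref{eq:z}) give $\bz_x=\bz_f$. Since $\scv_x$ is irreducible, $\scm$ is homothetic to $\scv$ near $x$, and the same holds for $\scm$. Theorem \ref{conj}.i follows because $J$ is the unit ideal away from the stated points.
\end{proof}

\section{Applications to \emph{p}-adic \emph{L}-functions}

\subsection{The regulator map}

Let $U=\mathrm{Sp}\,A\subset\tcc$ be large and $M=\scm(U)$. By the finiteness and base change theorems of \cite[\S4.4]{KPX}, the module
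\[
\scd(U)=\Drig(M^*)^{\Gamma=1,\varphi=\alpha}
\]
is finite projective and defines a coherent sheaf. Its fiber at $x$ embeds in $\mathbf D_{\mathrm{crys}}(M_x^*)^{\varphi=\alpha_x}$, with equality at almost all good points. Corollary 4.4.11 of \cite{KPX} gives a map $\mathrm{Exp}^*:\HIw(M)\to\Drig(M)^{\psi=1}$, which on fibers is localization at $p$ followed by Fontaine's isomorphism.

For $\eta\in\scd(U)$ and $Z\in\HIw(M)$, the element $F=\langle\eta,\mathrm{Exp}^*Z\rangle$ of $\srr_A$ satisfies $\psi F=\alpha^{-1}F$. Its fibers at good points lie in $\srr^+$ by \cite[Proposition I.11]{Col}, so $F\in\srr_A^+$. Thus $F$ is the Amice transform of a distribution $\mu_{\eta,Z}\in\cD_A$. As in \cite[\S4.1]{Han} we put
\[
\Log_\eta(Z)(\chi)=\int_{\Z_p^\times}\chi\,d\mu_{\eta,Z}.
\]
This is $\Lambda_A$-linear in $Z$ and $A$-linear in $\eta$, so it extends to meromorphic $Z$ and $\eta$. It commutes with specialization. For $Z\in\HIw(M_x)$ it has growth of order at most $v_p(\alpha_x)$.

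Let $x$ be good, and let $S_x$ be its eigenspace of cusp forms on $Y$. As the slope is not critical, $\mathbf D_{\mathrm{crys}}(M_x^*)^{\varphi=\alpha_x}$ pairs perfectly with $\{\omega_g:g\in S_x\}$. Let $\eta_x^{\cl}$ be the element with $\langle\eta_x^{\cl},\omega_g\rangle=a_1(g)$ for all $g\in S_x$. The next lemma is essentially \cite[Theorem 16.6]{Kato}. We recall the calculation, since the constants matter.

\begin{lem}\label{classical}
After multiplying $\mathrm{Exp}^*$ by one of $\pm1,\pm\sigma_{-1}$, depending only on the parity of the weight, the following holds. At each good point, $\eta^{\cl}_x$ is the unique element $\eta'$ of $\mathbf D_{\mathrm{crys}}(M_x^*)^{\varphi=\alpha_x}$ with $\Log_{\eta'}\circ\bz_x^{\cl}=\Lan$ on $M_x$.
\end{lem}

\begin{proof}
Extend scalars to $\mathbf C$. Up to sign, the Betti class of $\omega_g$ is the symbol
\[
\Phi_g\{r,s\}(P)=(2\pi i)^{k-1}\int_r^sg(\tau)P(\tau)\,d\tau,\qquad\deg P\le k-2.
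\]
The classes $\Phi_g$ and $F_\infty\Phi_g$ span $M_x$. Both maps carry $F_\infty$ to $-\sigma_{-1}$, so it suffices to compare them on the $\Phi_g$.

Let $\chi$ have large conductor $p^n$ and Gauss sum $\tau(\chi)$. For $0\le j\le k-2$ put $C=j!\,p^{n(j+1)}\alpha_x^{-n}\tau(\chi)^{-1}$. All signs below depend only on the parities of $k$, $j$ and $\chi$. Formula (\ref{eq:ball}) and the usual Mellin integral give
\[
\Lan(\Phi_g)(\chi^{-1}y^j)=\pm C\,(2\pi i)^{k-2-j}L(g,\chi,j+1).
\]
Let $Z_{n,j}$ be the image of a class $Z$ in $H^1(\Q_p(\mu_{p^n}),M_x(-j))$. The reciprocity law \cite[Th\'eor\`eme IV.2.1]{CC} gives
\[
\Log_{\eta'}(Z)(\chi^{-1}y^j)=\pm C\,\Big\langle\eta',\sum_{b\bmod p^n}\chi(b)\,\sigma_b\exp^*(Z_{n,j})\Big\rangle .
\]
For $Z=\bz_x^{\cl}(\Phi_g)$, Theorem 12.5 of \cite{Kato} evaluates the sum as $\pm(2\pi i)^{k-2-j}\omega_{g'}$. Here $g'$ is the value of $\sum_m\chi(m)m^{-s}T_mg$ at $s=j+1$, with $T_\ell=U_\ell$ for $\ell\mid N$. In particular $a_1(g')=L(g,\chi,j+1)$.

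So for $\eta'=\eta_x^{\cl}$ the two functions have the same values up to sign. Their squares have order at most $2v_p(\alpha_x)<k-1$, and are therefore equal by the theorem of Amice--V\'elu and Vi\v{s}ik. Thus the functions agree up to a sign on each component of $\scx$. This sign can be read off at $j=k-2$, where almost all the values are nonzero for $g\neq0$. It depends only on the parities of $k$ and of the component, as claimed. For $j=k-2$ the Euler product converges, so $g\mapsto g'$ is bijective. This gives uniqueness.
\end{proof}

We adopt this normalization of $\mathrm{Exp}^*$ from now on.

\begin{lem}\label{rhocl}
If $x$ is good of weight $k>j$, then $\rho_j=\eta_x^{\cl}$ in $M_x^*\otimes B_j$.
\end{lem}

\begin{proof}
Both are $G_{\Q_p}$-invariant. The module $M_x^*\otimes\mathbf C_p$ is a sum of copies of $\mathbf C_p$ and $\mathbf C_p(1-k)$, and its invariants pair perfectly with the $\omega_g$. So the two agree modulo $t$, by Lemma \ref{ES}. They agree modulo $t^j$ because $M_x^*\otimes\mathbf C_p(i)$ has no invariants for $0<i<k-1$.
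\end{proof}

For any family $V$ as in \S3.1, an element of $\Drig(V^*)$ has localizations $\iota_n=\varphi^{-n}$ in $\varprojlim_jV^*\widehat\otimes B_j$ for all large $n$ \cite{BC}. These commute with specialization. On a fiber $\iota_n$ is injective, being Taylor expansion at $\zeta_{p^n}-1$, and on $\Gamma$-invariants it is $\varphi^{-n}$ followed by the inclusion $\mathbf D_{\mathrm{crys}}\subset\mathbf D_{\mathrm{dR}}$.

\begin{lem}\label{hol}
Let $\eta\in\Drig(V^*)\otimes_A\mathrm{Frac}\,A$. If $\iota_n(\eta)\in V^*\widehat\otimes B_j$ for all $j$ and all large $n$, then $\eta\in\Drig(V^*)$.
\end{lem}

\begin{proof}
Suppose $\eta$ has a pole at $x$. Multiplying by an element of $A$ which vanishes at $x$, we obtain $\eta_1\in\Drig(V^*)$ with $\eta_{1,x}\neq0$. But $\iota_n(\eta_{1,x})=0$, which contradicts injectivity.
\end{proof}

\subsection{Specialization at arbitrary points}

\begin{prop}\label{eta}
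For large $U\subset\tcc$ there is a unique $\eta\in\scd(U)$ with $\Log_\eta\circ\bz=\Lan$ on $M$. For all large $n$ it satisfies
\begin{equation}\label{eq:eta}
\iota_n(\eta)=\rho\circ U_p^{-n}.
\end{equation}
\end{prop}

\begin{proof}
Put $K=\mathrm{Frac}\,A$. Since $M\otimes K=\scv(U)\otimes K$, there is a nonzero $a\in A$ with $a\bz(M)\subset\HIw(M)$. Expand the equations $\Log_\eta(a\bz(\Phi))=a\Lan(\Phi)$, for $\Phi\in M$, in power series on $\scx$. This gives a system of linear equations over $A$ for the unknown $\eta$. By Lemma \ref{classical}, its fiber at almost every good point has the unique solution $\eta_x^{\cl}$. Comparing minors, the system has a unique solution $\eta\in\scd(U)\otimes K$, and $\eta_x=\eta_x^{\cl}$ at almost every good point.

Fix $j$. By Lemma \ref{rhocl}, (\ref{eq:eta}) holds modulo $t^j$ at almost all good points of weight greater than $j$. There are infinitely many of these. Clearing denominators and expanding in an orthonormal basis of $B_j$, we see that it holds modulo $t^j$ on $U$. The right side of (\ref{eq:eta}) has no poles, so $\eta\in\scd(U)$ by Lemma \ref{hol}.
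\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, and end of the proof of Theorem \ref{zeta}]
By uniqueness, the sections of Proposition \ref{eta} glue to a global section $\eta$, and part ii holds. At a noble point $\scm_x=V_x^{\cl}$, so (\ref{eq:eta}) and Lemma \ref{ES} give $\langle\eta_x,\omega_{\mathbf f}\rangle=1$. This property determines $\eta$, as noble points are Zariski dense.

Now let $x\in\scc$ be arbitrary. We have $\bz(M)\subset\cS^{-1}\HIw(M)$ by Lemma \ref{lattice}, and $\eta$ is holomorphic. So part ii can be specialized, giving $\Lan=\Log_{\eta_x}\circ\bz_x$ on $\scm_x$. The left side is injective by Proposition \ref{inj}. Hence $\eta_x\neq0$, the map $\bz_x$ is injective, and part iii holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Choose a slope datum $(\Omega,h)$ around $x$. After shrinking $\Omega$, the connected component of $x$ in the corresponding piece of $\scc(N)$ meets no Eisenstein component and has no other point of weight $\kappa_x$. Let $H$ be the associated summand of $H_{\Omega,h}$. Its fiber at $\kappa_x$ is $H_x$. Let $U=\mathrm{Sp}\,A\subset\tcc$ be the normalization of the component, and let $\mathrm{tr}:A\to W$ be the trace. The Hecke algebra is reduced, so both maps
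\[
\scm(U)\xrightarrow{\,1\otimes\mathrm{tr}\,}H\longrightarrow\scv(U)
\]
become isomorphisms over $\mathrm{Frac}\,W$. Their composite is the natural map.

The first map carries $\Lan$, $\rho$ and the residues of Lemma \ref{partial} to their traces. In particular the residues vanish on $H$, so each element of $H$ is a partial symbol. Transport $\bz$ and $\mathrm{tr}\circ\eta$ to $H\otimes\mathrm{Frac}\,W$, and call the results $\bz_H$ and $\eta_H$. By Proposition \ref{eta} they satisfy $\Log_{\eta_H}\circ\bz_H=\Lan$, as well as (\ref{eq:z}) and (\ref{eq:eta}).

Since $\rho$ is defined on $H$, Lemma \ref{hol} gives $\eta_H\in\Drig(H^*)$. Lemma \ref{gen} and (\ref{eq:z}) give $\bz_H(H)\subset\cS^{-1}\HIw(H)$. We may therefore specialize the identity at $\kappa_x$. The resulting $\bz_x$ and $\eta_x$ are determined by (\ref{eq:z}) and (\ref{eq:eta}) in the single weight $\kappa_x$, so they depend on no choices.
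\end{proof}

\subsection{Eisenstein points of critical slope}

\begin{proof}[Proof of Theorem \ref{conj}.ii]
Since $N\not\equiv2\bmod4$, there is a primitive character $\varepsilon$ modulo $N$. Choose $k\geq4$ with $\varepsilon(-1)=(-1)^k$, and put
\[
G(\tau)=\sum_{(m,n)\neq(0,0)}\frac{\varepsilon(m)}{(m\tau+n)^k},\qquad g(\tau)=G(\tau)-\varepsilon(p)G(p\tau).
\]
Then $g$ is an eigenform with $U_pg=p^{k-1}g$. Its constant term at the cusp $0$ is a nonzero multiple of $(1-\varepsilon(p)p^{-k})L(\varepsilon,k)$, so it is nonzero. Hence its class in $H^1(\Delta,\mathrm{Sym}^{k-2})$ has nonzero restriction to the group generated by $u=\mat10{Np}1$.

The point $x\in\scc(N)$ defined by $g$ has positive slope, so it lies only on cuspidal components. These are new of level $N$, because $\varepsilon$ is primitive. By \cite[Theorem 2.16]{Bel}, the eigencurve is smooth at the critical refinement of a new Eisenstein series of weight greater than two. So in the notation of the previous proof, we may assume that $U$ is a neighborhood of $x$ in $\scc(N)$ itself, and that $H=\scv(U)$. The $A$-module $A^\vee=\mathrm{Hom}_W(A,W)$ is invertible, and we may assume it is free on a generator $l$. Since
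\[
M=\scm(U)=\mathrm{Hom}_A(A^\vee,H)\subset\mathrm{Hom}_W(A^\vee,H)=H\otimes_WA,
\]
the map $1\otimes l:M\to H$ is an isomorphism of $A[G_\Q]$-modules. The affinoid $U$ remains large however far we shrink it, since $x$ has integer weight.

Suppose the conjecture holds near $x$. After shrinking, each $\Phi\in M$ then has a class $Z\in\HIw(M)$ with $Z_{x'}=\bz_{x'}^{\cl}(\Phi_{x'})$ at all good points $x'$. Put $\mu=\mu_{\eta,Z}\in\cD_A$.

At a good point, $\Phi_{x'}$ extends to an overconvergent modular eigensymbol. The distributions $\mu_{x'}$ and $\Phi_{x'}\{0,\infty\}$ both satisfy $\psi=\alpha_{x'}^{-1}$, and they agree on $\Z_p^\times$ by Theorem \ref{main}. Their difference $F\in\srr^+_{E_{x'}}$ therefore satisfies $\varphi F=\alpha_{x'}F$. If $F\neq0$, its lowest term shows that $\alpha_{x'}$ is a power of $p$. This is impossible: if $x'$ has weight $k'$, then $\alpha_{x'}$ has complex absolute value $p^{(k'-1)/2}$, while $2v_p(\alpha_{x'})<k'-1$. So $\mu_{x'}=\Phi_{x'}\{0,\infty\}$. As $u$ fixes $0$, we get
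\[
\Phi\{\infty,u\infty\}=(u-1)\mu
\]
at all good points, and hence on $U$.

Thus every $\Phi\in M$ restricts to zero in $H^1(\langle u\rangle,\cD_A)$. Applying $l$, every element of $H$ restricts to zero in $H^1(\langle u\rangle,\cD_W)$. But the fiber of $H$ in weight $k$ surjects onto the classical eigenspace, which contains the class of $g$. This is a contradiction.
\end{proof}

\end{document}
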